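\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\pa}{\mathcal{P}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\urho}{\overline{\rho}}
\newcommand{\lrho}{\underline{\rho}}
\newcommand{\tmin}{\tau_{\min}}
\newcommand{\tmax}{\tau_{\max}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{The Escape Rate Formula for Billiards with Arbitrary Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a planar periodic Lorentz gas with finite horizon and a hole made
of finitely many boundary arcs and convex sets, of any size and in any position.
We prove that the upper exponential rate of the survival probability always equals
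the maximum of entropy minus Lyapunov exponent over the ergodic measures on the
survivor set, once periodic orbits that touch obstacles on both sides are left out.
The formula also holds in continuous time, and so for scattering by convex
obstacles without the no-eclipse condition. The rate is a true limit unless all
maximizing measures are aperiodic and have zero entropy. This exception occurs:
every table has a hole for which the escape rate does not exist.
\end{abstract}

The subject of this paper is the {\it rate of escape} from a billiard table with a hole.
A particle with random initial condition moves until it falls into the hole,
and one asks how fast the probability of survival decays.
For chaotic systems the expected answer is the {\it escape rate formula}: the rate
is Lyapunov exponent minus entropy, for the best invariant measure carried by
the orbits that never escape \cite{KG,ER}.
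Demers, Wright and Young \cite{DWY2} divided this into three questions.
Does the escape rate exist? Is it, or at least its upper or lower version, given by an
invariant measure? Does it satisfy a variational principle?
For the periodic Lorentz gas with small holes they answered all three
affirmatively, building on their work \cite{DWY1}.

We answer these questions for the Lorentz gas with holes of any size. No genericity,
mixing of the surviving dynamics, or spectral gap is assumed.
The second and third questions have a positive answer for every table and every hole,
if the rate is defined by a $\limsup$. The only measures that have to be
excluded lie on periodic orbits of an explicit degenerate kind.
The first question has a negative answer on every table, and we
show that failure can only be caused by aperiodic measures of zero entropy.

The difficulty with large holes is that a surviving orbit may pass
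extremely close to the hole, or to a scatterer, again and again and from both sides.
Pesin theory then supplies no neighborhood of it that survives,
and there is no visible reason for the orbit to influence Lebesgue measure.
Our main idea is to use {\it two} surviving orbits.
If they stay close for a long time and separate at both ends, then no obstacle can lie between them,
however near it comes. We show that the thin region between them carries
as much surviving mass as their expansion rate allows, up to a small exponential error.
Every aperiodic measure provides such pairs. When the entropy is positive there are pairs of
essentially every length. When it is zero their lengths may be sparse, and
the survival probability can then oscillate.

The escape rate formula was first proved for uniformly hyperbolic survivor sets that
stay away from the boundary of the hole \cite{B,Y}. It was extended to Anosov maps with
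Markov or small holes in \cite{CM1,CMT}. Scattering by convex obstacles
satisfying the no-eclipse condition is treated in \cite{GR,LM}.
For the Lorentz gas with small holes see \cite{DWY1,DWY2,D,Can}. Large holes that open only
at sparse times are treated in \cite{DL1}, and the survey \cite[Sect.~5.6.1]{DL2} notes the
lack of satisfactory results for large holes that are always open.

The closest earlier results are in \cite{DWY2} and \cite{DW}. The first of these proves,
for general holes, a lower bound on the survival probability in terms of measures that
approach the hole and the singularities slowly. The second proves for Anosov maps an upper bound in terms
of all measures on the survivor set. It shows that the two bounds agree for generic holes in dimension two,
and gives examples, built on periodic orbits, in which neither is sharp.
Measures that approach the singularities too fast for Pesin theory do occur in billiards \cite{CDLZ}.
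We know of no earlier example of a dispersing billiard without an escape rate.
As for tools, our symbolic compactification is similar to that of \cite{CD},
and our upper bound adapts Misiurewicz's proof of the variational principle.
The pairs of orbits are a geometric version of the bispecial words of
combinatorics \cite{Cas}, and the counterexample imitates the recursive construction of Sturmian sequences.

\medskip
Sect.~1 contains the statements. Sect.~2 sets up the symbolic dynamics and states the
main proposition on pairs of survivors, which is proved in Sect.~3.
Theorems 1--3 are deduced in Sect.~4, and the holes without an escape rate are built in Sect.~5.

\section{Formulation of Results}

\subsection{Basic definitions}

For an invertible map $f$ of a space $M$ with a hole, let $M^n$ be the set of points that survive
for $n$ steps. The {\it survivor set} $\Omega$ consists of the points that
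survive for all positive and negative times. For an initial distribution $\eta$, put
\[
\urho(\eta)=\limsup_{n\to\infty}\frac1n\log\eta(M^n),\qquad
\lrho(\eta)=\liminf_{n\to\infty}\frac1n\log\eta(M^n).
\]
The {\it escape rate exists} if these are equal. In any case $-\urho(\eta)$ is the
supremum of the exponents $\gamma$ for which $\eta(M^n)=O(e^{-\gamma n})$.
For an ergodic invariant probability measure $\mu$ we write $h(\mu)$ for its entropy and
$\chi(\mu)$ for its positive Lyapunov exponent.

\subsection{Setting of present work}

The table is the torus $\mathbb{T}^2$ minus finitely many disjoint convex scatterers,
with $C^3$ boundaries of positive curvature. We work with its lift to the plane.
The horizon is finite: every segment longer than some $\tmax$ meets the interior of a scatterer.
Tangencies are not counted as collisions. Thus $M$ is the set of
outgoing vectors $(r,\varphi)$ with $|\varphi|<\pi/2$, and $f:M\to M$ gives the next
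non-tangential collision. It preserves the probability measure
$d\nu=\mathrm{const}\cdot\cos\varphi\,dr\,d\varphi$.
The segment between consecutive collisions is called a {\it chord}, and $\tau$ denotes its length.
The exponent $\chi(\mu)$ is finite exactly when $\int|\log\cos\varphi|\,d\mu<\infty$.

A {\it hole} $H$ is a finite union of pieces of the following two types, whose lifts have pairwise disjoint
closures. The types are those of \cite{DWY1}, with no restriction on size.

\smallskip\noindent
{\it Type I.} An open arc, with distinct endpoints, in the boundary of a scatterer; or the whole boundary of a scatterer.

\smallskip\noindent
{\it Type II.} An open convex set whose closure is disjoint from the scatterers.

\smallskip\noindent
A trajectory escapes when it collides with a Type I piece or enters a Type II piece.
So $M^n$ is the set of points whose collisions $0,\dots,n$, and the chords between them, avoid $H$.
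By an {\it obstacle} we mean a Type II piece or the interior of a scatterer.

Sliding a collision point along its scatterer moves the incoming chord to one of its sides
and the outgoing chord to one of its sides. We give these two sides, and the direction of sliding, the same sign.
Labeling the sides of one chord by $+$ and $-$ thus labels the whole trajectory,
with left and right exchanged at each collision.

A {\it contact} of a surviving trajectory is either an interior point of a chord lying on the boundary
of an obstacle, or a collision at an endpoint of a Type I arc.
Its side is the side on which that obstacle or arc lies.
A periodic orbit in $\Omega$ is {\it pinched} if its bi-infinite trajectory has contacts on both sides. Let
\[
\E(H)=\{\mu \text{ ergodic}:\ \mu(\Omega)=1,\ \chi(\mu)<\infty,\ \mu
\text{ is not carried by a pinched orbit}\}.
\]

Finally, let $d_H(x)$ be the smallest of three numbers: $1$, the distance from the base point of $x$ to the Type I pieces,
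and the distance from the chord of $x$ to the obstacles other than the two that it joins.
We call $\mu$ {\it adapted to $H$} if $\int|\log d_H|\,d\mu<\infty$.

\subsection{Statement of results}

Let $\G$ be the set of probability measures whose density with respect to $\nu$ is bounded,
and is bounded away from zero within some positive distance of $\Omega$.

\medskip\noindent
{\bf Standing hypotheses for Theorems 1--3:} {\it The table and the hole are as in Sect.~1.2, and otherwise arbitrary.}

\begin{thm}{\bf (Escape rate formula).}
For every $\eta\in\G$,
\[
\urho(\eta)=\pa(H):=\sup_{\mu\in\E(H)}\big(h(\mu)-\chi(\mu)\big).
\]
The supremum is attained if $\E(H)\neq\emptyset$, and is $-\infty$ otherwise.
\end{thm}

Pinched orbits have to be excluded. Take an orbit of period two that touches Type II pieces on both sides,
and let the hole contain all of the boundary except two short arcs around its collision points.
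Then $\nu(M^n)=0$ for large $n$, although $\Omega$ carries a measure with $h-\chi$ finite.

\begin{thm}{\bf (Continuous time).}
Let $\mathcal S(t)$ be the Liouville measure of the set of initial conditions of the billiard flow that
do not escape during $[0,t]$. Then
\[
\limsup_{t\to\infty}\frac1t\log \mathcal S(t)=\sup_{\mu\in\E(H)}\frac{h(\mu)-\chi(\mu)}{\int\tau\,d\mu}\,.
\]
\end{thm}

\begin{thm}{\bf (Existence of the limit).}
Suppose $\mu\in\E(H)$ has positive entropy, or is periodic, or is adapted to $H$. Then
$\lrho(\eta)\ge h(\mu)-\chi(\mu)$ for all $\eta\in\G$.
Hence the escape rate exists unless every maximizing measure in Theorem 1 is
aperiodic, has zero entropy and is not adapted to $H$.
\end{thm}

Our last result shows that the $\limsup$ in Theorem 1 cannot be replaced by a limit.

\begin{thm}{\bf (Holes without an escape rate).}
Every table as in Sect.~1.2 has a hole, made of finitely many Type II pieces with $C^3$ boundaries of positive
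curvature, such that $\lrho(\eta)<\urho(\eta)$ for all $\eta\in\G$.
\end{thm}

\noindent{\bf Some consequences and limitations:}

\smallskip\noindent
1. {\it Scattering.} Consider finitely many disjoint convex bodies in the plane, with $C^3$ boundaries of positive curvature,
inside a disk. Put the disk in a large torus and fill its exterior with small scatterers belonging entirely to the hole,
so densely that a trajectory leaving the disk is absorbed almost at once.
Theorem 2 then gives the formula for the volume of the trajectories that stay in the disk up to time $t$.
No eclipse condition is needed. We do not know whether the limit always exists in this special case.

\smallskip\noindent
2. {\it Limiting distributions.} Let $\nu^{(n)}$ be the normalized image of $\nu|_{M^n}$ under $f^n$.
Then $\nu^{(n)}(M^1)=\nu(M^{n+1})/\nu(M^n)$. So for the holes of Theorem 4, $\nu^{(n)}$ has no weak limit that
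gives zero mass to the boundary of $M^1$. We do not construct limiting distributions for large holes.

\section{Relevant Dynamical Structures}

Throughout, $\tmin$ is the least distance between scatterers and $\kappa$ is their least curvature.
Until Sect.~5, the letters $C$ and $c$ denote positive constants depending only on the table and the hole.
Birkhoff sums are written $S_n$.

\subsection{A compact space of trajectories}

Let $\Sigma$ be the set of sequences $(q_i)_{i\in\mathbb Z}$, modulo lattice translations, with the following properties.
Each $q_i$ lies on the boundary of a scatterer $O_i$, with $O_i\ne O_{i+1}$.
The chord $[q_i,q_{i+1}]$, of length $\tau_i$ and unit direction $e_i$, misses the interiors of all scatterers.
With $\bn_i$ the outward normal at $q_i$,
\[
e_i-e_{i-1}=2c_i\bn_i,\qquad c_i=\langle e_i,\bn_i\rangle\ge0 .
\]
Thus a tangency may or may not be listed among the $q_i$. The space $\Sigma$ is compact in the product topology.
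We identify $M$ with the set where all $c_i>0$. There the shift is $f$, and we denote the shift by $f$ on all of $\Sigma$.
The sequences that avoid $H$ form a closed set $\Sigma_H$, and $\Omega=\Sigma_H\cap M$.

\begin{lemma}\label{coding}
There is $\theta<1$ such that if $x,x'\in\Sigma$ have the same scatterers for $|i|\le n$, then
\[
|e_i'-e_i|^2+c_i|q_i'-q_i|^2\le C\theta^{\,n-|i|}\qquad(|i|<n).
\]
The sequence $(O_i)$ determines $x$. A finite trajectory is determined by its scatterers and its two endpoints.
\end{lemma}

\begin{proof}
We use a nonlinear version of the usual monotone quadratic form. Write $\Delta$ for differences between $x'$ and $x$, and put
$Q_i=\langle\Delta e_i,\Delta q_i\rangle$. Along a chord,
\[
\langle\Delta e_i,\Delta q_{i+1}\rangle-Q_i=(\tau_i+\tau_i')(1-\langle e_i,e_i'\rangle)\ge\tmin|\Delta e_i|^2 .
\]
By convexity, $\langle\bn_i',\Delta q_i\rangle\ge0$ and $\langle\bn_i,\Delta q_i\rangle\le-\frac\kappa2|\Delta q_i|^2$. So at a collision,
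\[
Q_i-\langle\Delta e_{i-1},\Delta q_i\rangle=2c_i'\langle\bn_i',\Delta q_i\rangle-2c_i\langle\bn_i,\Delta q_i\rangle
\ge\kappa c_i|\Delta q_i|^2 .
\]
Hence $Q_i$ is nondecreasing, and
\begin{equation}\label{Q}
Q_{i+1}-Q_{i-1}\ge\tmin|\Delta e_i|^2+\kappa c_i|\Delta q_i|^2\ge2\sqrt{\kappa\tmin c_i}\,|Q_i| .
\end{equation}
By finite horizon and compactness, there are $K$ and $c_*>0$ such that among any $K$ consecutive indices one has $c_i\ge c_*$.
So a positive $Q_i$ grows exponentially in forward time, and a negative one in backward time.
As $Q_i$ is bounded, $|Q_i|\le C\theta^{n-|i|}$, and \eqref{Q} gives the first claim.

If all scatterers agree, then all $\Delta e_i$ vanish, and $\Delta q_i=0$ for some $i$.
A ray has only one first point on a given scatterer, so all $\Delta q_i$ vanish.
If two finite trajectories share their scatterers and endpoints, the monotone quantity above vanishes at both ends.
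So again all $\Delta e_i$ vanish.
\end{proof}

Thus $(\Sigma,f)$ is a subshift on a finite alphabet, namely the pairs $(O_i,O_{i+1})$ modulo translation.
We write $[x]_i^j$ for the cylinder of trajectories with the same scatterers as $x$ from time $i$ to time $j$.

\subsection{The unstable Jacobian}

Let $\kappa_i$ be the curvature at $q_i$ and put $k_i=2\kappa_i/c_i$. We use the standard description of the derivative \cite{CM2}.
It acts on the transverse displacement and its rate of change, both taken just before a collision, by
\[
A_i=\begin{pmatrix}1+\tau_ik_i&\tau_i\\ k_i&1\end{pmatrix}.
\]
The recursion $B_{i+1}=\big(\tau_i+(k_i+B_i)^{-1}\big)^{-1}$ is a uniform contraction, also where $k_i=\infty$.
It defines continuous functions $B_i$ on $\Sigma$ with $c\le B_i\le C$. Put
\[
\psi_i=\psi\circ f^i=\log\big(1+\tau_i(k_i+B_i)\big).
\]
Then $\psi:\Sigma\to[c,\infty]$ is continuous, $e^{\psi_i}\asymp 1/c_i$, and $\chi(\mu)=\int\psi\,d\mu$.
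In particular, invariant measures on $\Sigma$ with $\int\psi\,d\mu<\infty$ are carried by $M$.
On $M$ the matrices $A_i$ are positive and $A_i(1,B_i)^T=e^{\psi_i}(1,B_{i+1})^T$. Therefore
\begin{equation}\label{norm}
\|A_{j-1}\cdots A_i\|\asymp e^{\psi_i+\dots+\psi_{j-1}} .
\end{equation}

\begin{lemma}\label{cyl}
If $E\subset M$ is a Borel subset of one cylinder $[x]_0^n$, then $\nu(E)\le C\sup_Ee^{-S_n\psi}$.
\end{lemma}

\begin{proof}
The map $(r_0,\varphi_0)\mapsto(r_0,r_n)$ is injective on $E$ by Lemma \ref{coding}.
The derivative $|\partial r_n/\partial\varphi_0|$ is at least the first entry of $A_{n-1}\cdots A_1(\tau_0,1)^T$,
which is at least $c\,e^{\psi_1+\dots+\psi_{n-1}}$. Since $c_0\le Ce^{-\psi_0}$, we get
$d\nu\le Ce^{-S_n\psi}\,dr_0\,dr_n$.
\end{proof}

\subsection{Main Proposition for pairs of survivors}

Call $x\in M$ {\it $(\ve,\ell)$-tempered} if $c_i\ge\ell^{-1}e^{-\ve|i|}$ for all $i$.
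This restricts only the angles of the actual collisions. A tempered trajectory may pass
arbitrarily close to the hole and to other scatterers, and may touch them.

\begin{proposition}\label{main}
There is a constant $C_0$ such that the following holds for all small $\ve>0$, all $\ell\ge1$ and all $n\ge n(\ve,\ell)$.
Let $x,y\in\Omega$ be $(\ve,\ell)$-tempered, and suppose that for some $n'>n$,
\[
y\in[x]_{-n}^{n},\qquad y\notin[x]_{-n}^{n'},\qquad y\notin[x]_{-n'}^{n}.
\]
Then there are integers $a,b\in[(1-C_0\ve)n,\,n']$ and a Borel set $Z\subset M\cap[x]_{-a}^b$ such that:
\begin{itemize}
\item[(a)] every $z\in Z$ avoids $H$ from time $-a$ to time $b$;
\item[(b)] $f^iz$ is within distance $e^{-\ve|i|}$ of $f^ix$, for $z\in Z$ and $-a\le i<b$;
\item[(c)] $\nu(Z)\ge\exp\big(-\sum_{-a<i<b}\psi_i(x)-34\ve(a+b)\big)$.
\end{itemize}
\end{proposition}

\section{Survivors between Two Survivors}

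\subsection{Geometry near a trajectory}

Fix $x\in M$ with its sides labeled. For a point of $\partial O_i$ near $q_i$, let $s_i$ be its signed arclength from $q_i$,
and use the coordinate $v_i=c_is_i$. Up to an error $O(s_i^2)$, this is the
displacement of the point transverse to either adjacent chord of $x$.

Let $D_i$ be numbers with $c_j\ge1/D_i$ for $|j-i|\le1$. We always take them larger than a constant
depending on the table and the hole, and use powers of $D_i$ to absorb other constants.
A {\it solution} on an interval of indices is a polygon with vertices on the $\partial O_i$ that obeys
the law of reflection at its interior vertices and satisfies $|v_j|\le D_i^{-15}$ for $|j-i|\le1$.
At this stage the other obstacles are ignored. The trajectory $x$ is the zero solution.

The law of reflection says that the $s_i$-derivative of the length of the polygon vanishes.
At $x$, the length of chord $i$ has second derivatives
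\[
\kappa_ic_i+\frac{c_i^2}{\tau_i},\qquad-\frac{c_ic_{i+1}}{\tau_i},\qquad\kappa_{i+1}c_{i+1}+\frac{c_{i+1}^2}{\tau_i}
\]
in $(s_i,s_{i+1})$, and its third derivatives are bounded. Divide the law of reflection by $c_i$ and write it in the coordinates $v$.
The resulting equation has second derivatives at most $CD_i^3$. By the mean value theorem, the difference $w$ of two solutions satisfies
\begin{equation}\label{jacobi}
\Big|\frac{w_{i+1}-w_i}{\tau_i}-\frac{w_i-w_{i-1}}{\tau_{i-1}}-k_iw_i\Big|\le D_i^{-10}\big(|w_{i-1}|+|w_i|+|w_{i+1}|\big).
\end{equation}
Moreover, if $|v_{i-1}|,|v_i|\le D_i^{-19}$, the equation determines a unique continuation $v_{i+1}$, and
\begin{equation}\label{step}
|v_{i+1}|\le D_i^2\max(|v_{i-1}|,|v_i|).
\end{equation}
The same holds with time reversed. Put $\beta=\min(1,\kappa\tmin/2)$.

\begin{lemma}\label{cone}
Let $w\not\equiv0$ be the difference of two solutions.
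\begin{itemize}
\item[(a)] If $|w_{i-1}|\le(1+\beta)|w_i|$, then $w_iw_{i+1}>0$ and $|w_{i+1}|\ge(1+\beta)|w_i|$.
The same holds with time reversed.
\item[(b)] If $w_{i-1}w_{i+1}>0$, then $w_i$ has the same sign as its neighbors.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) we have $w_i\neq0$, since otherwise $w\equiv0$. Say $w_i>0$. As $k_i\ge2\kappa$, \eqref{jacobi} gives
\[
(w_{i+1}-w_i)/\tau_i\ge\tfrac32\kappa w_i-D_i^{-10}(3w_i+|w_{i+1}|),
\]
which implies the claim. For (b), suppose $w_{i\pm1}>0\ge w_i$. Then the left side of \eqref{jacobi} is at least
$(w_{i-1}+2|w_i|+w_{i+1})/\tmax$, which is impossible.
\end{proof}

In particular, if $|w_i|$ is smallest at $i=m$, then on each side of $m$ the sign of $w$ is constant and $|w_i|$ grows exponentially away from $m$.

For an $(\ve,\ell)$-tempered $x$ with $\ve$ small, we take $D_i=De^{\ve|i|}$. Here $D=D(\ve,\ell)\ge2\ell$ is so large that
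$\sum_iD_i^{-8}\le1$. Then $|v_i|\le D_i^{-20}$ for all $i$ is more than enough for \eqref{jacobi} and \eqref{step}.

\begin{lemma}\label{growth}
With this choice, a solution $v$ satisfies, for $j'<m<j$,
\begin{align*}
|v_j|&\le Ce^{\psi_m+\dots+\psi_{j-1}}\max(|v_{m-1}|,|v_m|),\\
|v_{j'}|&\le Ce^{\psi_{j'+1}+\dots+\psi_{m-1}}\max(|v_{m-1}|,|v_m|).
\end{align*}
\end{lemma}

\begin{proof}
Put $U_i=(v_i,(v_i-v_{i-1})/\tau_{i-1})^T$. By \eqref{jacobi}, $U_{i+1}=(A_i+E_i)U_i$ with $\|E_i\|\le D_i^{-8}$.
The entries of $A_i$ are bounded below, so $|A_i+E_i|\le(1+CD_i^{-8})A_i$ entry by entry. Now apply \eqref{norm}.
In backward time, argue in the same way with the matrices $A_i^{-1}$. They become positive after conjugation by $\mathrm{diag}(1,-1)$,
and a $2\times2$ matrix of determinant one has the same norm as its inverse.
\end{proof}

The other ingredient is an elementary observation.

\medskip\noindent
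{\bf Geometric Fact ($\dagger$):} {\it Suppose two surviving trajectories hit the same scatterers and are sufficiently close.
Then no obstacle meets the thin region between two corresponding chords, and no Type I piece has a point between two corresponding collision points.}

\medskip\noindent
Indeed, an obstacle is open and connected, misses the boundary of the region, and is too wide to fit inside it.
Similarly, a Type I arc is too long to fit between the two points.

\subsection{Proof of Proposition \ref{main}}

\noindent{\bf 1. The time window.}
Let $[-a,b]$ be the largest interval containing $0$ on which $y$ has the same scatterers as $x$ and
its coordinates $u_i$ satisfy $|u_i|\le D_i^{-20}$. Clearly $a,b\le n'$.
Lemma \ref{coding} gives $|u_i|\le C\theta^{(n-|i|)/2}$ for $|i|<n$. So $a,b\ge(1-C_0\ve)n$ for large $n$, with $C_0=42/|\log\theta|$.

We claim that
\begin{equation}\label{ends}
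\max(|u_{b-1}|,|u_b|)\ge D_b^{-23}.
\end{equation}
If not, the rays of $x$ and $y$ leaving collision $b$ differ by $O(D_b^{-22})$ in position and direction.
Both points are tempered, so each ray, when prolonged, penetrates its next scatterer to a depth of at least $cD_b^{-2}$.
The other ray therefore crosses that scatterer too. Two such close rays cannot cross two disjoint scatterers in opposite orders,
so the next scatterers coincide. Then \eqref{step} gives $|u_{b+1}|\le D_b^{-21}\le D_{b+1}^{-20}$, contradicting the maximality of $b$.
The analog of \eqref{ends} holds at $-a$.

\medskip\noindent{\bf 2. The closest approach.}
Let $m\in[-a,b]$ minimize $|u_i|$. If $m=b$, then Lemma \ref{cone} and \eqref{ends} give
$|u_0|\ge(1+\beta)^{b-1}D_b^{-23}$. This is absurd when $\ve$ is small and $n$ is large. Likewise $m\ne-a$.
So $-a<m<b$, and $|u_b|\ge D_b^{-23}$, $|u_{-a}|\ge D_{-a}^{-23}$. Put
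\[
R=\min(|u_{m-1}|,|u_{m+1}|)>0 .
\]
Then $|u_m|\le R$, and $|u_{m\pm1}|\le D_m^2R$ by \eqref{step}. Lemma \ref{growth} yields
\begin{equation}\label{R}
R^2\ge c\,D_m^{-4}D_{-a}^{-23}D_b^{-23}\exp\Big(-\sum_{-a<i<b}\psi_i\Big).
\end{equation}

\medskip\noindent{\bf 3. Choice of a safe side.}
The trajectories $x$ and $y$ may cross near time $m$. Near the crossing there is too little room between them,
and we must step to one side.

Parametrize chord $i$ of $x$ affinely by $t\in[i,i+1]$, and extend $u$ to $[m-1,m+1]$ by linear interpolation.
Fix $\omega\in(0,\frac18)$, depending only on the table and the hole, with the following property.
The $\omega$-neighborhood of a piece of trajectory of parameter length $8\omega$ meets the closure of at most one obstacle,
and contains at most one endpoint of a Type I arc. Let
\[
N=\{t\in[m-1,m+1]:|u(t)|\le\omega R\}.
\]
We choose a chord $j\in\{m-1,m\}$ and a sign $\varsigma$.

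\smallskip\noindent{\it Case A: $|u_m|\le\omega R$.} The slope of $u$ is at least $R/2$ in modulus on both chords,
so $N\subset[m-4\omega,m+4\omega]$. The only obstacle near this piece is the interior of $O_m$.
The points of $\partial O_m$ with coordinates $0$ and $u_m$ are outside $H$, and at most one arc ends nearby.
Hence we can move from the coordinate $u_m/2$ in at least one direction $\varsigma$ without entering $H$, as long as we stay within distance $\omega$ of $q_m$.
Take this $\varsigma$, and $j=m$.

\smallskip\noindent{\it Case B: $|u_m|>\omega R$.} Now $N$ meets a chord only if $u$ changes sign on it.
By Lemma \ref{cone}(b), this happens on at most one of the two chords. If it does, call that chord $j$.
Then $N$ is an interval of length at most $2\omega$ in its interior.
Suppose an obstacle other than the two at the ends of the chord comes within $\omega$ of this piece.
The part of it that projects orthogonally to the piece is convex and misses the chord, so it lies on one side.
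Let $\varsigma$ be the opposite side. Any choice not specified here is arbitrary.

\medskip\noindent{\bf 4. The set $Z$.}
Consider the polygons with
\begin{equation}\label{Z}
D_m^{-3}R\le\varsigma\,(v_i-\tfrac12u_i)\le2D_m^{-3}R\qquad\text{for }i=j,\ j+1,
\end{equation}
continued by the law of reflection. Applying \eqref{jacobi} to $u$ and to $v$, and using $k_m\le CD_m$, we get
\begin{equation}\label{dev}
|v_i-\tfrac12u_i|\le D_m^{-1}R\qquad\text{for }i=m-1,\ m,\ m+1.
\end{equation}
Recall that $|u_m|\le R\le|u_{m\pm1}|$, and that $D_m^{-1}$ is much smaller than $\beta$. So both $w=v$ and $w=u-v$ satisfy
$|w_m|\le(1+\beta)|w_{m\pm1}|$, and in both cases $w_{m\pm1}$ has the sign of $u_{m\pm1}$.
By Lemma \ref{cone}(a) these signs persist as we move away from $m$. Inductively, the polygon continues to a solution on all of $[-a,b]$, with
\begin{equation}\label{between}
v_i\text{ strictly between }0\text{ and }u_i\qquad\text{for all }i\ne m .
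\end{equation}

\medskip\noindent{\bf 5. These polygons are surviving trajectories.}
On a chord not adjacent to vertex $m$, the sign of $u$ is the same at both ends.
By \eqref{between}, the chord of the polygon lies between those of $x$ and $y$. By ($\dagger$) it meets no obstacle.
Likewise no vertex other than $m$ lies in $H$.

Over each of the two remaining chords of $x$, the chords of $y$ and of the polygon are graphs of affine functions.
These differ from the linear interpolations $u(t)$ and $v(t)$ by at most $CD_m^2\max_{|i-m|\le1}(u_i^2+v_i^2)\le D_m^{-10}R$.
For $t\notin N$, \eqref{dev} shows that the polygon lies between $x$ and $y$, and ($\dagger$) applies.
A chord never enters the two convex scatterers at its ends. It remains to consider $t\in N$ and the vertex $m$.

In Case A there is no other obstacle near $N$, and the vertex avoids $H$ by the choice of $\varsigma$.
In Case B the vertex lies between those of $x$ and $y$. If there is an obstacle near $N$, its points over $N$ lie on the side
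$-\varsigma$ of the chord of $x$. By ($\dagger$) they lie on that side of the chord of $y$ as well, hence on that side of the mean of the two chords.
By \eqref{Z}, the polygon is displaced from this mean toward $\varsigma$ by at least $D_m^{-3}R-2D_m^{-10}R>0$. So it misses the obstacle.

Let $Z$ be the set of phase points of these trajectories at time $0$. We have proved (a), and (b) follows from \eqref{between} and \eqref{dev}.

\medskip\noindent{\bf 6. The measure of $Z$.}
In the coordinates $(s_j,s_{j+1})$, the density of $\nu$ is a constant times the product of the two cosines divided by the chord length.
On $Z$ these cosines are at least $c_j/2$ and $c_{j+1}/2$. So $d\nu\ge c\,dv_j\,dv_{j+1}$, and
$\nu(Z)\ge cD_m^{-6}R^2$ by \eqref{Z} and the invariance of $\nu$. Together with \eqref{R}, this gives
\[
\nu(Z)\ge c\,D^{-56}e^{-33\ve(a+b)}\exp\Big(-\sum_{-a<i<b}\psi_i\Big),
\]
which implies (c) for large $n$. \hfill$\square$

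\section{Proofs of Theorems 1--3}

\subsection{Upper bound}

\begin{lemma}\label{pinched}
Let $p$ lie on a pinched orbit. There is $k$ such that $p$ is the only point of $M\cap[p]_{-k}^k$ that avoids $H$ from time $-k$ to time $k$.
\end{lemma}

\begin{proof}
Let $L$ be the period and put $k_1=2L+2$. If $k$ is large, then by Lemma \ref{coding} any such point $x$ defines a solution $u$ along $p$
on $[-k_1,k_1]$. Suppose $u\not\equiv0$. By Lemma \ref{cone}, $u$ has a constant strict sign, say $+$, during more than two periods.
In that time $p$ has a contact on the $+$ side. The obstacle or arc in question then has points between the two trajectories, contradicting ($\dagger$).
\end{proof}

\begin{proposition}\label{upper}
Let $\alpha\ge0$ and $\Lambda=\limsup\frac1n\log\int_{M^n}e^{\alpha S_n\tau}d\nu$. If $\Lambda>-\infty$, there is $\mu\in\E(H)$ with
$h(\mu)-\chi(\mu)+\alpha\int\tau\,d\mu\ge\Lambda$.
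\end{proposition}

\begin{proof}
Put $\phi=\alpha\tau-\psi$. This function is upper semicontinuous on $\Sigma$.
Consider the cylinders $W$ on the times $0,\dots,n$ with $\nu(W\cap M^n)>0$. There are only countably many periodic points.
So by Lemma \ref{cyl} we can choose a non-periodic $x_W\in W\cap M^n$ with $\nu(W\cap M^n)\le Ce^{-S_n\psi(x_W)}$.
Since $\tau$ is continuous on $\Sigma$, the sum $S_n\tau$ varies by $o(n)$ on $W$. Hence
\[
\int_{M^n}e^{\alpha S_n\tau}d\nu\le e^{o(n)}Z_n,\qquad Z_n=\sum_We^{S_n\phi(x_W)} .
\]
Let $\pi_n$ give mass $e^{S_n\phi(x_W)}/Z_n$ to $x_W$, and put $\mu_n=\frac1n\sum_{i<n}f^i_*\pi_n$. Then
\[
\log Z_n=\mathrm{Ent}(\pi_n)+n\int\phi\,d\mu_n ,
\]
where Ent denotes Shannon entropy. Let $\mu$ be a limit of the $\mu_n$ along a subsequence that realizes $\Lambda$.
The $x_W$ lie in distinct cylinders, and cylinders are open and closed. So Misiurewicz's argument \cite[Theorem 9.10]{W} gives
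$\limsup\frac1n\mathrm{Ent}(\pi_n)\le h(\mu)$ along this subsequence. By semicontinuity, $h(\mu)+\int\phi\,d\mu\ge\Lambda$.
In particular $\int\psi\,d\mu<\infty$.

The set of sequences that meet $H$ at collision $0$ or on chord $0$ is open, and has $\mu_n$-measure zero. So $\mu$ is carried by $\Sigma_H\cap M=\Omega$.
For a pinched $p$, Lemma \ref{pinched} shows that $f^ix_W\notin[p]_{-k}^k$ for $k\le i\le n-k$. Therefore $\mu([p]_{-k}^k)=0$.
So almost every ergodic component of $\mu$ belongs to $\E(H)$. Some such component has $h+\int\phi\ge\Lambda$.
\end{proof}

\subsection{Lower bounds}

\begin{proposition}\label{lower}
Let $\mu\in\E(H)$ and $\delta>0$. For infinitely many $n$ there is a set $Y_n\subset M^n$, within distance $\delta$ of $\Omega$, such that
\[
\nu(Y_n)\ge e^{n(h(\mu)-\chi(\mu)-\delta)}\qquad\text{and}\qquad S_n\tau\ge n\Big(\int\tau\,d\mu-\delta\Big)\ \text{ on }Y_n .
\]
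If $\mu$ has positive entropy, is periodic, or is adapted to $H$, this holds for all large even $n$.
\end{proposition}

\begin{proof}
Write $h$ and $\chi$ for $h(\mu)$ and $\chi(\mu)$, and take $\ve$ much smaller than $\delta$.
By the ergodic theorem there are $\ell$ and $G\subset\Omega$, with $\mu(G)>3/4$, such that every $x\in G$ is $(\ve,\ell)$-tempered and satisfies
\[
\Big|\sum_{-a<i<b}\psi_i(x)-(a+b)\chi\Big|\le\ve(a+b)+\ell\qquad\text{for all }a,b\ge1,
\]
together with the same estimate for $\tau$ and its mean. Each point of the sets $Y_n$ built below has the same scatterers as a point of $G$ on a
time interval containing $0$. So the claim about $S_n\tau$ will follow from the continuity of $\tau$ on $\Sigma$.

\medskip\noindent{\bf A. Aperiodic measures of zero entropy.}
A set of points with a common forward sequence of scatterers has $\mu$-measure zero.
Otherwise that sequence would be periodic by Poincar\'e recurrence, and $\mu$ would be periodic. The same holds for backward sequences.

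Choose $x\in G$ such that $\mu(G\cap[x]_{-n}^n)>0$ for all $n$. For each $n$ there is then a point $y\in G\cap[x]_{-n}^n$ whose scatterers differ from those of $x$
both in the future and in the past. Proposition \ref{main} gives arbitrarily large $a$ and $b$, and a set $Z$ with
$\nu(Z)\ge e^{-(\chi+35\ve)(a+b)-\ell}$. Take $Y_{a+b}=f^{-a}Z$.

\medskip\noindent{\bf B. Measures of positive entropy.}
Let $n$ be large, and put $n'=\lceil(1+\ve)n\rceil$, $n_0=\lceil(1-C_0\ve)n\rceil$ and $\ve'=\ve h/10$.
By the Shannon--McMillan theorem, there is $G_n\subset G$ with $\mu(G_n)\ge1/2$ such that for $x\in G_n$,
\begin{gather*}
\mu(G\cap[x]_{-n}^n)\ge e^{-2n(h+\ve')},\qquad \mu([x]_{-n_0}^{n_0})\le e^{-2n_0(h-\ve)},\\
\mu([x]_{-n}^{n'}),\ \mu([x]_{-n'}^{n})\le e^{-(n+n')(h-\ve')} .
\end{gather*}
For the first bound, note that all but a set of small measure is covered by $e^{2n(h+\ve'/2)}$ cylinders. Those among them
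in which $G$ has measure less than $e^{-2n(h+\ve')}$ contribute at most $e^{-n\ve'}$ to $\mu(G)$.

Since $\ve h>5\ve'$, the two longer cylinders cannot cover $G\cap[x]_{-n}^n$.
So every $x\in G_n$ has a partner $y\in G$ as in Proposition \ref{main}. We obtain a set $Z(x)\subset[x]_{-n_0}^{n_0}$ that survives from time $-n_0$ to time $n_0$, with
\[
\nu(Z(x))\ge e^{-2n'(\chi+35\ve)-\ell}.
\]
The set $G_n$ meets at least $\frac12e^{2n_0(h-\ve)}$ cylinders $[x]_{-n_0}^{n_0}$. Choose one $x\in G_n$ in each, and let $Y_{2n_0}$ be the union of the
disjoint sets $f^{-n_0}Z(x)$. As $n$ varies, $n_0$ takes every large value.

\medskip\noindent{\bf C. Periodic measures and adapted measures of zero entropy.}
This case is close to the lower bounds of \cite{DWY2}. After enlarging $\ell$, we can choose $x\in G$ and a labeling with the following property.
Apart from the scatterers at its ends, any obstacle within distance $\ell^{-1}e^{-\ve|i|}$ of chord $i$ lies on its $-$ side,
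and the same holds for any Type I arc that close to $q_i$.
For an adapted measure we can arrange that there are no such obstacles or arcs. For a periodic measure we use that the orbit is not pinched.

Put $R=e^{-(\chi+22\ve)n}$, and consider the solutions with $R\le v_0\le2R$ and $v_0\le v_1\le(1+\beta)v_0$.
For large $n$, Lemma \ref{growth} shows inductively that they continue to $[-n,n]$ with $|v_i|\le D_i^{-20}$.
By Lemma \ref{cone}(a) all $v_i$ are positive. Hence they are surviving trajectories, and their measure is at least $cR^2$.
Let $Y_{2n}$ be the set of their phase points at time $-n$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorems 1 and 3]
Let $\eta\in\G$. Its density is bounded below on $Y_n$ when $\delta$ is small. So Proposition \ref{lower} gives $\urho(\eta)\ge\pa(H)$.
Since the sets $M^n$ decrease, it also gives the inequality in Theorem 3.
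The density is bounded above, so by Proposition \ref{upper} with $\alpha=0$, either $\urho(\eta)=-\infty$ or $\urho(\eta)\le h(\mu)-\chi(\mu)$ for some $\mu\in\E(H)$.
This proves the formula and shows that the supremum is attained.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Call the right side $-\gamma$. Flowing $Y_n$ for times up to $\tmin$ shows that
\[
\mathcal S\Big(n\Big(\int\tau\,d\mu-\delta\Big)-\tmin\Big)\ge c\,\nu(Y_n).
\]
So the $\limsup$ is at least $-\gamma$, and in particular $\gamma\ge0$.

Conversely, the collisions of a trajectory that survives until a large time $t$ give a point of some $M^n$ with $S_n\tau\ge t-2\tmax$. Hence, for $\alpha\ge0$,
\[
\mathcal S(t)\le Ce^{-\alpha(t-2\tmax)}\sum_n\int_{M^n}e^{\alpha S_n\tau}d\nu .
\]
If $\alpha<\gamma$, then $h(\mu)-\chi(\mu)+\alpha\int\tau\,d\mu\le(\alpha-\gamma)\tmin<0$ for all $\mu\in\E(H)$, and the series converges by Proposition \ref{upper}.
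Let $\alpha$ increase to $\gamma$. If $\gamma=0$ there is nothing to prove.
\end{proof}

\section{Proof of Theorem 4}

We adjust two small disks in the hole infinitely many times. Each adjustment forces survivors to leave a certain periodic orbit
about once every $T$ periods, where $T$ is very large. Time intervals of $3T/2$ periods fit this pattern badly, and abnormally little mass survives them.

\subsection{Critical holes}

All holes in this section consist of Type II pieces. Two of the pieces are round disks, called {\it gates}. Only their radii will be changed.

Call such a hole {\it critical} if $\Sigma_H=\bp\cup\bq$, where $\bp$ is a periodic orbit in $M$ and $\bq$ is an orbit in $M$ homoclinic to it,
and if the sides can be labeled continuously on $\bp\cup\bq$, and the gates named $G^-$ and $G^+$, so that:
\begin{itemize}
\item[(i)] $\bp$ has contacts, all of them with $G^-$ and on the $-$ side;
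\item[(ii)] $\bq$ has contacts, all of them with $G^+$ and on the $+$ side;
\item[(iii)] $\bq$ tends to $\bp$ from the $+$ side in both time directions.
\end{itemize}
The following local description uses only (i)--(iii). From now on, constants may depend on the critical hole.

Let $L$ be the period of $\bp$ and $\lambda=e^{L\chi(\bp)}$ its unstable multiplier, which is positive because the labeling is periodic.
A $C^2$ diffeomorphism of the plane is $C^1$ conjugate to its derivative near a saddle \cite{H}. So there is a small $C^1$ chart about a point of $\bp$ in which
\[
f^L(X,Y)=(X/\lambda,\lambda Y).
\]
By the linear case of Lemma \ref{cone}, a nonzero Jacobi field that decays in one time direction never changes sign or vanishes.
We orient the axes so that increasing $X$ or $Y$ moves the trajectory to the $+$ side.
By (iii), $\bq$ passes through a point $(0,Y_0)$ and later through a point $(X_0,0)$, with $X_0,Y_0>0$ as small as we like.

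In a small neighborhood $V$ of $\bp\cup\bq$, trajectories alternate between runs and excursions. A {\it run of length $d$} consists of $d$ steps of $f^L$ in the chart.
An {\it excursion} follows $\bq$ from near $(0,Y_0)$ to near $(X_0,0)$.
The stable and unstable manifolds are transversal, so excursions have $C^1$ coordinates $(X',Y')$, where $X'$ is the value of $X$ at the start and $Y'$ is the value of $Y$ at the end.
As usual near a transverse homoclinic orbit, every bi-infinite sequence of large run lengths is realized by exactly one trajectory in $V$.

A run between two excursions is {\it complete}. Its points are
$(X\lambda^{-t},Y\lambda^{t-d})$, $0\le t\le d$, with $(X,Y)$ close to $(X_0,Y_0)$.
Moreover $(X,Y)\to(X_0,Y_0)$ as the lengths of this run and its two neighbors tend to infinity.

Now increase the radius of $G^-$ by a small $\delta^-\ge0$ and decrease that of $G^+$ by a small $\delta^+\ge0$. For $V$ small, a trajectory in $V$ survives exactly when
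\begin{equation}\label{gates}
\begin{split}
F_j(X,Y)&\ge\delta^-\quad\text{at every point of every run, for all }j,\\
E_k(X',Y')&\le\delta^+\quad\text{at every excursion, for all }k.
\end{split}
\end{equation}
Here $j$ ranges over the contacts of $\bp$ in one period, and $k$ over the finitely many contacts of $\bq$.
The functions $F_j$ and $E_k$ are the changes in the signed distance from the relevant chord to the center of the gate, counted positive toward the $+$ side.
They are $C^1$ and vanish at the origin. All their partial derivatives are positive near the origin. Indeed, each one is the value of a Jacobi field that
decays in one time direction and is positive far out in the other.

Finally, by compactness of $\Sigma$ there is $K_0$ such that, for all small $\delta^\pm$, a trajectory that survives from time $-K_0$ to time $K_0$ lies in $V$ at time $0$.

\subsection{Every table has a critical hole}

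Let $\bp$ be the orbit of period two along a shortest segment joining two scatterers. This segment touches no third scatterer.

We use the following standard consequence of mixing \cite[Theorem 3.13]{BSC}; see also \cite[Sect.~2.4]{DWY1}.
There is a rectangle in $M$ such that every local unstable manifold has a forward iterate with a smooth piece crossing it in the unstable direction,
and every local stable manifold has a backward iterate with a smooth piece crossing it in the stable direction.

Apply this to the local stable manifold of $\bp$ and to a piece of its unstable manifold disjoint from $\bp$. We get a transverse homoclinic orbit without tangencies.
By the inclination lemma, iterates of that piece accumulate in $C^1$ on the local unstable manifold of $\bp$, which crosses $\{\varphi=0\}$ transversally.
So the unstable manifold contains a point with $\varphi=0$ that is not on $\bp$ and whose past has no tangencies.
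Its orbit $\bq$ is its own time reversal. It is therefore homoclinic to $\bp$, without tangencies.

The orbit $\bq$ traverses each of its chords twice, and by symmetry both passages have the same labeling.
Its two tails consist of the same chords, and these lie strictly on one side of the chord of $\bp$. Call that side $+$. This gives (iii).

Let $\Gamma$ be the union of the chords of $\bp$ and $\bq$ in the torus. It is a compact, countable union of segments that accumulate only on the chord of $\bp$.
Let $G^-$ be a small disk tangent to the chord of $\bp$ on its $-$ side, with closure disjoint from all chords of $\bq$.
Let $G^+$ be a small disk tangent to one chord of $\bq$ on its $+$ side, with closure disjoint from all other chords and from the closure of $G^-$.
Then (i) and (ii) hold, and we get a neighborhood $V$ as above.

Any other chord of a sequence in $\Sigma$ meets $\Gamma$ in a countable set. By compactness there is $\ell_0>0$ such that every chord outside $V$
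contains a segment of length $\ell_0$ at distance at least $\ell_0$ from $\Gamma$, the gates and the scatterers.
Take the periodic array of scatterers and shrink it by a large integer factor. Add to the hole the interiors of those small copies
that are disjoint from $\Gamma$, the closed gates and the scatterers. By finite horizon, they block every chord outside $V$.

So all survivors lie in $V$. If a survivor had two excursions, then at one of them we would have $X'\ge0$ and $Y'>0$.
This gives $E_k>0$, which violates \eqref{gates} with $\delta^+=0$. Hence $\Sigma_H=\bp\cup\bq$, and the hole is critical.

\subsection{From one critical hole to the next}

Let $H$ be critical and $T$ a large integer. Let $\bp'$ be the periodic orbit in $V$ whose runs all have length $T$.
Let $\bq'$ be the orbit with one run of length $T+1$ and all others of length $T$. It is homoclinic to $\bp'$.
Define the hole $H_T$ by taking $\delta^-$ to be the least value of the $F_j$ along $\bq'$, and $\delta^+$ the greatest value of the $E_k$ along $\bp'$.

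\begin{lemma}\label{next}
For large $T$ we have $\delta^-\asymp\lambda^{-T/2}$ and $\delta^+\asymp\lambda^{-T}$. The hole $H_T$ is critical, with orbits $\bp'$ and $\bq'$ and with the signs exchanged.
\end{lemma}

\begin{proof}
{\it Asymptotics.} Consider a trajectory whose runs all have length at least $T-C$, and let $T\to\infty$. At an excursion between runs of lengths $d_-$ and $d_+$,
\[
E_k=(1+o(1))\big(a_k'\lambda^{-d_-}+b_k'\lambda^{-d_+}\big).
\]
The least value of the $F_j$ along a complete run of length $d$ is $(1+o(1))\Phi(d)$, where
\[
\Phi(d)=\min_j\min_{t\in\mathbb Z}\big(a_j\lambda^{-t}+b_j\lambda^{t-d}\big)\asymp\lambda^{-d/2}.
\]
The constants $a_j,b_j,a_k',b_k'$ are positive. At a minimizing pair $(j,t)$, comparison with $t+1$ shows that the first term is at most $\lambda$ times the second.
So $\Phi(d+1)\le\theta'\Phi(d)$ for a constant $\theta'<1$. It follows that
\[
\delta^-=(1+o(1))\Phi(T+1),\qquad\delta^+=(1+o(1))\lambda^{-T}\max_k(a_k'+b_k').
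\]
It also follows that $\bp'$ misses the closure of the new $G^-$, and that $\bq'$ touches it only during the long run.

\smallskip{\it Run lengths of survivors.} A bi-infinite survivor lies in $V$. By the first condition in \eqref{gates}, all its runs are finite.
By the second, they have length at least $T-C$. The asymptotics now apply, and the first condition excludes lengths $d\ge T+2$.

Suppose some run has length $d\le T-1$. Choose $k$ maximizing $a_k'+b_k'$. The values of $E_k$ at the two ends of this run add up to at least
\[
(1+o(1))(a_k'+b_k')(\lambda+\lambda^{-1})\lambda^{-T}>2\delta^+,
\]
a contradiction. So all runs have length $T$ or $T+1$.

\smallskip{\it Comparison.} Take two different trajectories $x$ and $x'$ with these run lengths, aligned at an excursion.
Suppose that in each time direction either their run lengths always agree, or $x'$ has the longer run at the first discrepancy.
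We claim that $x'$ lies strictly on the $-$ side of $x$ between the discrepancies.

Indeed, after $T$ steps of a first discrepant run in the future, $x$ is near $(0,Y_0)$ and $x'$ is near $(0,Y_0/\lambda)$. So there $x'$ is on the $-$ side.
The same holds in the past, with $X$ in place of $Y$. In between, $x'$ is a solution along $x$.
By Lemma \ref{cone}, a solution that is negative at both ends of an interval is negative throughout, and one that is bounded on a half-line has constant sign on it. The claim follows.

Apply it first to $x=\bp'$ and $x'=\bq'$, aligned at any excursion. We find that $\bq'$ misses the closure of the new $G^+$, and tends to $\bp'$ from the $-$ side in both time directions.
So $\bp'$ and $\bq'$ both survive. Next let $x=\bq'$, and let $x'$ have at least two long runs, one of them aligned with that of $\bq'$.
Then $x'$ enters $G^-$ at the place where $\bq'$ touches it. So there are no other survivors. With the signs exchanged, (i)--(iii) hold for $\bp'$ and $\bq'$.
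\end{proof}

\subsection{Oscillation of the survival probability}

\begin{lemma}\label{osc}
Put $n=\lfloor T/2\rfloor L$ and $n'=\lfloor3T/2\rfloor L$. For large $T$, the hole $H_T$ satisfies
\[
\nu(M^n)>e^{-1.01\,\chi(\bp)\,n}\qquad\text{and}\qquad\nu(M^{n'})<e^{-1.06\,\chi(\bp)\,n'} .
\]
\end{lemma}

\begin{proof}
Put $d=\lfloor T/2\rfloor$, and consider the points of the chart with $X\in[X_0/2,X_0]$ and $\lambda^dY\in[Y_0/2,Y_0]$.
For $d$ steps of $f^L$ they stay in the chart, with $F_j\ge c\lambda^{-d/2}>\delta^-$. No other obstacle is near. Their measure is at least $c\lambda^{-d}$, which proves the first inequality.

For the second, put $N=\lfloor3T/2\rfloor$ and take a point of $M^{n'}$. After discarding a bounded number of collisions at both ends, its trajectory lies in $V$, satisfies \eqref{gates},
and begins and ends in the chart. Let $X_{\rm in}$ be its initial $X$-coordinate and $Y_{\rm out}$ its final $Y$-coordinate. These could a priori have either sign.

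In the middle of a run of length $d$ we have $F_j\le C\lambda^{-d/2}$. So every run has length at most $T+C$.
If an excursion lies between two complete runs, both have length at least $T-C$, by the second condition in \eqref{gates}.
Hence there are at most two excursions, and the run lengths add up to $N-O(1)$.
Since $N-2T/5>T+C$, some excursion is at least $T/5$ periods away from both ends. We claim that
\begin{equation}\label{thin}
\min(|X_{\rm in}|,|Y_{\rm out}|)\le\lambda^{-T/10}.
\end{equation}

Suppose not, and consider the run preceding this excursion. If it is complete, it starts with $X$ close to $X_0$.
Otherwise it is the first run and has length at least $T/5-O(1)$. It then starts with $|Y|\le C\lambda^{-T/5}$, and the condition $F_j>0$ at that point forces $X_{\rm in}>0$.
In both cases the run starts with $X\ge\lambda^{-T/10}$. In the same way, the run following the excursion ends with $Y\ge\lambda^{-T/10}$.
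One of these two runs has length at most $3T/4$. So at the excursion $X'$ and $Y'$ are positive, and
\[
E_k\ge c\,(X'+Y')\ge c\lambda^{-T/10-3T/4}>\delta^+ .
\]
This contradiction proves \eqref{thin}.

There are $O(T^2)$ possibilities for the run lengths and for the numbers of discarded collisions. Fix one of them.
The lines $X_{\rm in}=\mathrm{const}$ are unstable curves. Along each of them, $Y_{\rm out}$ is a monotone function of the initial $Y$-coordinate,
with derivative at least $c\lambda^N$ in modulus. So the set satisfying \eqref{thin} has measure at most $C\lambda^{-N-T/10}$. Therefore
\[
\nu(M^{n'})\le CT^2\lambda^{-N-T/10}\le CT^2\lambda^{-(1+1/15)N},
\]
and $1/15>0.06$.
\end{proof}

\subsection{The limiting hole}

Start with the critical hole $H^{(0)}$ of Sect.~5.2. Using Lemma \ref{next}, define critical holes $H^{(i+1)}=(H^{(i)})_{T_i}$, with periodic orbits $\bp_i$ belonging to $H^{(i)}$.
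Lemma \ref{osc} gives two strict inequalities for $H^{(i+1)}$, at times $n_i$ and $n_i'$.

For fixed $n$, the number $\nu(M^n)$ depends continuously on the radii of the gates, because the chords tangent to a given circle form a null set.
The radii change by $O(\lambda_i^{-T_i/2})$ at step $i$, where $\lambda_i$ is the multiplier of $\bp_i$.
So if the $T_i$ increase fast enough, the holes converge to a hole $H$ that satisfies all these inequalities:
\[
\frac1{n_i}\log\nu(M^{n_i})\ge-1.01\,\chi(\bp_i),\qquad\frac1{n_i'}\log\nu(M^{n_i'})\le-1.06\,\chi(\bp_i).
\]
We can also keep all the radii so close to their initial values that every $\bp_i$ lies in the first neighborhood $V$.
The exponents $\chi(\bp_i)$ are then bounded above, and they are bounded below because $\psi$ is.
Along a subsequence they converge to some $\chi_\infty\in(0,\infty)$. Hence
\[
\lrho(\nu)\le-1.06\,\chi_\infty<-1.01\,\chi_\infty\le\urho(\nu).
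\]
For $\eta\in\G$ we have $\lrho(\eta)\le\lrho(\nu)$, since the density is bounded, and $\urho(\eta)=\urho(\nu)$ by Theorem 1.
This proves Theorem 4. \hfill$\square$

\end{document}
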